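\documentclass[11pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,text={160mm,240mm},centering]{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{quest}[theorem]{Question}
\newtheorem{condition}[theorem]{Condition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Ext}{\operatorname{Ext}}
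\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title[A lifting principle for zero-cycles]{A lifting principle for zero-cycles on K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that rational equivalences between zero-cycles on a non-supersingular K3 surface lift along every projective deformation of the surface, in equal and in mixed characteristic. The orbits of a class specialize onto the orbits of its specialization if and only if its level in O'Grady's filtration does not drop. It follows that constant cycle curves, like rational curves, deform with the surface and lift to characteristic zero once further components are added. We also show that a simple vector bundle can be deformed with prescribed second Chern class in the Chow group.
\end{abstract}
\maketitle
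\tableofcontents

\section{Introduction}
Let $R$ be a complete discrete valuation ring with fraction field $K$ and algebraically closed residue field $k$. Let $\X$ be a smooth projective $R$-scheme with special fiber $X_0$ and geometric generic fiber $X=\X_{\bar K}$. Reduction of points induces a homomorphism $\CH_0(X)\to \CH_0(X_0)$, $\alpha\mapsto\alpha_0$. Thus rationally equivalent zero-cycles have rationally equivalent reductions. We are concerned with the converse.

\begin{quest}\label{question}
\begin{enumerate}
\item[(a)] Do two rationally equivalent effective zero-cycles on $X_0$ lift to rationally equivalent effective zero-cycles on $X$?
\item[(b)] Given $\alpha\in\CH_0(X)$, does every effective cycle of class $\alpha_0$ lift to an effective cycle of class $\alpha$?
\end{enumerate}
\end{quest}

For curves, (b) holds if $h^0(\alpha)=h^0(\alpha_0)$, by cohomology and base change. For surfaces with $p_g>0$ the Chow group is not representable (\cite{Mum68}) and this argument has no counterpart. The theory of semiregularity (\cite{Bl72}) does not apply either, since it only keeps track of cohomology classes. In fact the answer to (a) is negative in general. Two points on a line of the Fermat surface of degree $d\geq 7$ are rationally equivalent, while no two distinct points of a very general surface of degree $d$ in $\P^3_{\mathbb C}$ are (\cite{Vo94}).

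On a K3 surface $Y$ rational equivalences are plentiful (see \cite{Ma04} and \cite{Vo15}). Beauville and Voisin showed in \cite{BV04} that all points lying on rational curves have the same class $c_Y$. More generally, an integral curve on $Y$ is called a \emph{constant cycle curve} if its geometric generic point has class $c_Y$. Huybrechts introduced these curves in \cite{Hu14} and raised the problem of how far they behave like rational curves. A basic property of rational curves is that they deform with the surface and lift from characteristic $p$, possibly after further components are added. This was established in increasing generality in \cite{MM83}, \cite{BHT11}, \cite{LL12} and \cite{CGL22} by deforming stable maps. Whether constant cycle curves have the same property is an instance of Question \ref{question}. Deforming the curve as a stable map does not answer it: a curve of genus $g$ moves in a family of dimension at least $g$, and the constant cycle property is lost when it moves.

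In this article we answer Question \ref{question} for K3 surfaces. For a K3 surface $Y$ over an algebraically closed field $F$ we put
$$A(Y):=\CH_0(Y)/\Z c_Y.$$
Two cycles of the same degree are rationally equivalent if and only if they agree in $A(Y)$. The \emph{orbits} and the \emph{level} of a class $\alpha\in A(Y)$ are
$$O_n(\alpha):=\{(x_1,\dots,x_n)\in Y(F)^n\mid [x_1]+\dots+[x_n]=\alpha\},\qquad \lambda(\alpha):=\min\{n\geq 0\mid O_n(\alpha)\neq\emptyset\}.$$
The classes of level at most $n$ form the $n$-th step of the filtration defined by O'Grady in \cite{OG13}. A subvariety of $Y^n$ is a \emph{constant cycle subvariety of class $\alpha$} if its geometric generic point has class $\alpha$. We work under the following condition.

\begin{condition}\label{cond}
$(\star)$ The fibers of $\X$ are K3 surfaces and the Picard number of $X_0$ is less than $22$.
\end{condition}

The assumption on the Picard number is automatic if $k$ has characteristic zero. In characteristic $p$ it excludes the supersingular surfaces, and it cannot be omitted (Remark \ref{remsupersingular}). Specialization induces a map $A(X)\to A(X_0)$, and $\lambda(\alpha_0)\leq\lambda(\alpha)$. Our main theorem says that the level plays the role which $h^0$ plays for curves.

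\begin{theorem}[Thm. \ref{mainintext}]\label{main}
Assume $(\star)$ and let $\alpha\in A(X)$.
\begin{enumerate}
\item Let $x_1,\dots,x_m,y_1,\dots,y_n\in X_0(k)$ satisfy $\sum[x_i]=\sum[y_j]$ in $A(X_0)$. Then these points lift to points of $X$ which satisfy the same relation in $A(X)$.
\item The reduction maps $O_n(\alpha)\to O_n(\alpha_0)$ are surjective for all $n$ if and only if $\lambda(\alpha_0)=\lambda(\alpha)$.
\item If $\lambda(\alpha_0)=\lambda(\alpha)$, then every constant cycle subvariety of $X_0^n$ of class $\alpha_0$ is contained in the specialization of a constant cycle subvariety of $X^n$ of class $\alpha$.
\end{enumerate}
\end{theorem}

For example, let $y\in X(\bar K)$ be a point whose reduction $y_0$ does not have class $c_{X_0}$. Then every point rationally equivalent to $y_0$ is the reduction of a point rationally equivalent to $y$. The Picard number is allowed to jump, so the curves which carry a given rational equivalence on $X_0$ need not lift.

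The case $\alpha=0$, $n=1$ settles the deformation problem for constant cycle curves.

\begin{corollary}[Cor. \ref{corcurves}]
Assume $(\star)$. An integral curve on $X_0$ is a constant cycle curve if and only if it is a component of the specialization of a constant cycle curve on $X$.
\end{corollary}

In Section \ref{seccurves} we deduce that every constant cycle curve on a complex projective K3 surface is a component of a limit of constant cycle curves on the generic polarized K3 surface. We also deduce that \emph{every} curve on a non-supersingular Kummer surface over $\bar\F_p$, $p>2$, occurs in the reduction of a constant cycle curve on any projective lift.

By a theorem of Mukai (\cite{Muk84}), a simple vector bundle on $X_0$ deforms as soon as its determinant does. In Section \ref{secbundles} we refine this to the Chow group.

\begin{theorem}[Thm. \ref{bundlesintext}]
Assume $(\star)$. Let $E_0$ be a simple vector bundle on $X_0$ whose determinant lifts to $\X$. Let $\alpha\in A(X)$ satisfy $\alpha_0=c_2(E_0)$ and $\lambda(\alpha)=\lambda(\alpha_0)$. Then, after a finite extension of $R$, the bundle $E_0$ lifts to a vector bundle $E$ on $\X$ with $c_2(E|_X)=\alpha$ in $A(X)$.
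\end{theorem}

In particular a simple bundle with $c_2\in\Z c_{X_0}$ whose determinant lifts has a lift with $c_2\in \Z c_X$. For rigid bundles in characteristic zero this follows from results of Huybrechts, O'Grady and Voisin (\cite{Hu10}, \cite{OG13}, \cite{Vo15}), by which $c_2$ is always such a multiple.

As for rational curves, the proof is a dimension count. We show that a relation between $m$ points of $X_0$ lies in a family of relations of dimension $m+1$, and that the special fiber only has room for dimension $m$. For complete intersections the first statement is Riemann--Roch. An arbitrary relation is obtained from complete intersections by cancelling pairs of equal points, and here the dimension could drop too much. If it does, the cancelled point can be moved onto an ample rational curve, where it can be deleted at the expected cost. The use of an ample rational curve to bound the dimension of orbits is due to Voisin (\cite{Vo15}).

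\section{Zero-cycles on K3 surfaces}
We collect the results on K3 surfaces which we need. They hold in every characteristic.

\begin{theorem}\label{facts}
Let $Y$ be a K3 surface over an algebraically closed field $F$.
\begin{enumerate}
\item \textup{(Bogomolov, Mumford; see \cite{MM83} and \cite{LL12})} Every ample linear system on $Y$ contains a divisor all of whose components are rational curves.
\item \textup{(\cite{BV04})} All points lying on rational curves have the same class $c_Y\in\CH_0(Y)$. The intersection of two divisor classes is a multiple of $c_Y$.
\item \textup{(\cite{Mum68}, \cite[Appendix to Lecture 1]{Bl80})} Assume that the Picard number of $Y$ is less than $22$, and let $\Omega$ be an algebraic closure of $F(Y)$. Then the generic point of $Y$ has non-zero class in $A(Y_\Omega)$.
\end{enumerate}
\end{theorem}

In \cite{BV04} the ground field is $\mathbb C$, but the deduction of (2) from (1) does not use this. Every point lies on the intersection of two very ample divisors. By (2) its negative is therefore effective in $A(Y)$, so the level of every class is finite.

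If $\Omega/F$ is an extension of algebraically closed fields, then $A(Y)\to A(Y_\Omega)$ is injective, since a rational equivalence over $\Omega$ can be spread out and restricted to an $F$-point. Rational curves specialize to unions of rational curves. Hence the specialization map of \cite[20.3]{Fu98} preserves the Beauville--Voisin class and induces a map on the groups $A$.

\begin{lemma}\label{lemspec}
Let $\Y\to T$ be a smooth projective family of K3 surfaces over a noetherian scheme and let $\beta$ be an integral linear combination of sections. Then the set of points $t\in T$ such that $\beta$ vanishes in $A(\Y_{\overline{k(t)}})$ is stable under specialization.
\end{lemma}
\begin{proof}
Suppose that $\beta$ vanishes at $t$ and that $t'\neq t$ is a specialization of $t$. There is a discrete valuation ring $V$ and a morphism $\Spec V\to T$ with image $\{t,t'\}$ (\cite[II, 7.1.7]{EGA}). The vanishing of $\beta$ holds over a finite extension of the fraction field of $V$. We replace $V$ by a discrete valuation ring of this extension which dominates it, and apply the specialization map.
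\end{proof}

\begin{remark}\label{remlevel}
The level of $\alpha\in A(Y)$ does not change under an extension $\Omega/F$ of algebraically closed fields. Indeed, if a point of $Y^n(\Omega)$ has class $\alpha$, then by Lemma \ref{lemspec} so do the closed points in the closure of its image in $Y^n$.
\end{remark}

\section{Families of relations}
From now on we assume $(\star)$. Then $X$ also has Picard number less than $22$, so Theorem \ref{facts}(3) applies to every geometric fiber of $\X$. Our results are insensitive to finite extensions of $R$.

We fix a relatively very ample line bundle $L$ on $\X$ with $H^i(X_0,L^j)=0$ for all $i,j>0$. Then sections of $L^j$ lift from $X_0$ to $\X$ for $j>0$. By semicontinuity and Serre duality, $H^1(L^j)=0$ on both fibers for all $j\in\Z$. We choose a divisor in $|L|$ on $X$ with rational components. After a finite extension of $R$ it is defined over $K$, and we denote its closure by
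$$C\subset\X.$$
This is a relatively ample Cartier divisor, flat over $R$. Every geometric point of $C$ has class zero in the group $A$ of its fiber.

We use the following standard facts on an integral projective $R$-scheme $V$. Its closed points are the $k$-points of its special fiber, and their local rings have dimension $\dim V$. Either $V$ is a $k$-variety, in which case we call it \emph{vertical}, or $V$ is flat over $R$. In the flat case $\dim V=\dim V_K+1$, and every closed point is the reduction of a $\bar K$-point. If $V\to W$ is a surjection of such schemes, then its generic fiber has dimension $\dim V-\dim W$.

A \emph{signed tuple} of length $m$ is a point $x=(x_1,\dots,x_m)\in X_0(k)^m$ together with signs $\varepsilon_1,\dots,\varepsilon_m\in\{\pm1\}$. Its cycle is $\sum\varepsilon_ix_i$, and its class is the class of this cycle in $A(X_0)$. We write $-x$ for the tuple with the opposite signs and $(x,x')$ for a concatenation. The empty tuple is allowed.

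\begin{definition}\label{defrelation}
Let $B$ be an integral projective $R$-scheme and let $\beta=\sum n_ja_j$ be a formal integral linear combination of $R$-morphisms $a_j:B\to\X$. A \emph{$\beta$-relation} with signs $\varepsilon_1,\dots,\varepsilon_m$ is an integral closed subscheme $\Lambda\subset B\times_R\X^m$ such that
$$\sum_i\varepsilon_i[x_i]=\beta(b):=\sum_jn_j[a_j(b)]\quad\text{in }A(\X_\Omega)$$
for every geometric point $(b,x_1,\dots,x_m)\in\Lambda(\Omega)$.
\end{definition}

Here $\X^m$ is the fiber power over $R$. By Lemma \ref{lemspec} it is enough to check the condition at the generic point of $\Lambda$. When we say that $(b,x)$ lies on $\Lambda$, for $b\in B(k)$ and a signed tuple $x$, it is understood that the signs agree. All notions are invariant under permutation of the entries. Until Section \ref{secbundles} we only need $B=\Spec R$ and $B=\Spec k$, and we then omit $b$ from the notation.

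\begin{lemma}[Deletion]\label{lemdelete}
Let $(b,x,z)$ lie on a $\beta$-relation $\Lambda$, where $z$ is a point of $C$ with either sign. Then $(b,x)$ lies on a $\beta$-relation of dimension at least $\dim\Lambda-1$.
\end{lemma}
\begin{proof}
Let $f:\Lambda\to Y$ be the surjection given by forgetting the last coordinate, and let $D\subset\Lambda$ be the preimage of $C$ under the last projection. Since the points of $C$ have class zero, every irreducible component of $f(D)$ is a $\beta$-relation. We need a component through $y:=(b,x)$ of dimension at least $\dim\Lambda-1$. Let $r$ be the dimension of the generic fiber of $f$. This fiber is a closed subscheme of the K3 surface $\X_{k(Y)}$.

If $r=2$, the fiber is the whole surface. Then all points of this surface, over any algebraically closed extension of $k(Y)$, have the same class. This contradicts Theorem \ref{facts}(3).

If $r=1$, the fiber meets the ample divisor $C$. Hence $f(D)=Y$, and $\dim Y=\dim\Lambda-1$.

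Let $r=0$, so that $\dim Y=\dim\Lambda$. Assume that all components of $f(D)$ through $y$ have codimension at least $2$ in $Y$. Let $U$ be an affine open neighborhood of $y$ in $Y$ which meets no other component of $f(D)$. Let $\Lambda'$ be the normalization of $f^{-1}(U)$ and $D'\subset\Lambda'$ the preimage of $D$. Then $D'$ is not empty. Since $C$ is relatively ample and $\Lambda'$ is finite over $U\times_R\X$, the scheme $\Lambda'\setminus D'$ is affine. Consider the Stein factorization
$$\Lambda'\xrightarrow{\,g\,}U'\to U.$$
The scheme $U'$ is affine and normal, $g$ is proper and birational, and $g(D')$ has codimension at least $2$ in $U'$. A regular function on $\Lambda'\setminus D'$ is therefore regular at all points of codimension one of $U'$, hence on $U'$. It follows that $\Lambda'\setminus D'\to U'$ is an isomorphism. So $\Lambda'\setminus D'$ is proper over $U'$, and thus closed in $\Lambda'$. This forces $D'=\emptyset$, a contradiction.
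\end{proof}

The first consequence is an upper bound for vertical relations. Over $\mathbb C$ its first part follows from \cite{Mum68}, and its second part is due to Voisin (\cite{Vo15}).

\begin{lemma}\label{lembound}
Let $B=\Spec k$, let $\beta$ be a zero-cycle on $X_0$ and let $\Lambda\subset X_0^m$ be a $\beta$-relation. Then $\dim\Lambda\leq m$. If all signs are positive, then $\dim\Lambda\leq m-\lambda(\beta)$.
\end{lemma}
\begin{proof}
We use induction on $m$. Both statements are clear if $\Lambda$ is a point, and in particular if $m=0$. Otherwise one of the projections $\Lambda\to X_0$ is not constant, so its image meets $C$. Lemma \ref{lemdelete} gives a $\beta$-relation in $X_0^{m-1}$ of dimension at least $\dim\Lambda-1$, to which the induction hypothesis applies.
\end{proof}

\begin{lemma}[Cancellation]\label{lemcancel}
Let $(b,x,z,-z)$ lie on a $\beta$-relation $\Lambda$, where $z\in X_0(k)$. Then $(b,x)$ lies on a $\beta$-relation of dimension at least $\dim\Lambda-2$.
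\end{lemma}
\begin{proof}
Consider the closed subset of $\Lambda$ on which the last two coordinates agree, and let $\Gamma$ be an irreducible component through the given point. The diagonal of $\X\times_R\X$ is locally defined by two equations, so $\dim\Gamma\geq\dim\Lambda-2$. Let $Y$ be the image of $\Gamma$ under the map forgetting the last two coordinates. It is a $\beta$-relation through $(b,x)$.

If the fiber of $\Gamma\to Y$ over $(b,x)$ is finite, then $\dim Y=\dim\Gamma$ and we are done. Otherwise this fiber is a closed subset of $X_0$ of positive dimension, and so contains a point $z'$ of $C$. Then $(b,x,z',-z')$ lies on $\Lambda$, and we apply Lemma \ref{lemdelete} twice.
\end{proof}

\section{Main theorem: lifting rational equivalences}
We now show that every relation on $X_0$ lies in a family which is too large to be vertical.

\begin{definition}
A signed tuple of length $m$ is \emph{good} if it lies on a $0$-relation $\Lambda\subset\X^m$ of dimension at least $m+1$. Here $B=\Spec R$.
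\end{definition}

By Lemma \ref{lembound} the special fiber of such a $\Lambda$ has dimension at most $m$. Hence $\Lambda$ is flat over $R$ with fibers of pure dimension $m$. The empty tuple is good. If $x$ is good, then so is $-x$. A pair $(z,-z)$ is good because it lies on the diagonal of $\X^2$.

\begin{lemma}\label{lemconcat}
Let $(b,x)$ lie on a $\beta$-relation $\Lambda$, and let $x'$ be a good tuple of length $m'$. Then $(b,x,x')$ lies on a $\beta$-relation of dimension $\dim\Lambda+m'$. In particular a concatenation of good tuples is good.
\end{lemma}
\begin{proof}
Let $\Lambda'$ be a $0$-relation of dimension $m'+1$ through $x'$. The projection $\Lambda\times_R\Lambda'\to\Lambda$ is flat with fibers of pure dimension $m'$. So every irreducible component of $\Lambda\times_R\Lambda'$ has dimension $\dim\Lambda+m'$, and each of them is a $\beta$-relation.
\end{proof}

By a \emph{complete intersection} on a geometric fiber of $\X$ we mean the cycle $[s,t]$ of a finite scheme $\{s=t=0\}$, where $s$ and $t$ are sections of $L^a$ and $L^b$ with $0<a<b$.

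\begin{lemma}\label{lemci}
A tuple with positive signs whose cycle is a complete intersection on $X_0$ is good.
\end{lemma}
\begin{proof}
Let the cycle be $[s,t]$ and put $(L^2)=2d$. The length of the tuple is $N=2abd$. We lift $s$ and $t$ to $\X$. Together with a uniformizer of $R$ the lifts form a regular sequence, so their common zero scheme is finite and flat over $R$. The given tuple is therefore the reduction of a point $\tilde x\in X^N(\bar K)$ whose cycle is a complete intersection of type $(a,b)$ on $X$.

Let $P$ be the projective bundle over the space of lines in $H^0(X,L^a)$ whose fiber over $\langle s\rangle$ is the space of lines in $H^0(X,L^b)/sH^0(X,L^{b-a})$. By Riemann--Roch we have $h^0(X,L^j)=j^2d+2$ for $j>0$. Hence
$$\dim P=(a^2d+1)+\big(b^2d-(b-a)^2d-1\big)=N.$$
Let $P^\circ\subset P$ be the open subset on which $Z=\{s=t=0\}$ is finite. The Koszul resolution and the vanishing of all groups $H^1(X,L^j)$ give
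$$H^0(X,I_Z\otimes L^j)=sH^0(X,L^{j-a})+tH^0(X,L^{j-b}).$$
Taking $j=a$ and $j=b$, we see that $Z$ determines the point of $P^\circ$. By Bertini's theorem the general $Z$ is reduced. So the closure $W$ of the image of $P^\circ\to\Sym^NX$ is irreducible of dimension $N$.

Choose an irreducible component $W'$ of the preimage of $W$ in $X^N$ which surjects onto $W$. After permuting the coordinates of $W'$ we may assume that $\tilde x\in W'$. The geometric generic point of $W'$ is a complete intersection, so it has class zero by Theorem \ref{facts}(2). The closure of the image of $W'$ in $\X^N$ is thus a $0$-relation of dimension $N+1$ through the given tuple.
\end{proof}

\begin{lemma}\label{lemgenerate}
Every zero-cycle on $X_0$ which is rationally equivalent to zero is an integral linear combination of complete intersections.
\end{lemma}
\begin{proof}
Let $D\subset X_0$ be an integral curve and $f\in k(D)^\times$. For large $a$ there is a section $s$ of $L^a$ which vanishes to order exactly one along $D$. Write $\dv(s)=D+\sum m_iD_i$. By the Chinese remainder theorem there is a rational function $h$ on $X_0$ which is a unit at the generic points of $D$ and the $D_i$, and which restricts to $f$ on $D$ and to $1$ on each $D_i$. For large $b>a$ we can write $h=t/t'$, where $t$ and $t'$ are sections of $L^b$ which vanish on no component of $\dv(s)$. Then
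$$[s,t]-[s,t']=\dv(h|_D)+\sum m_i\dv(h|_{D_i})=\dv(f).$$
\end{proof}

\begin{proposition}\label{propgood}
Every signed tuple of class zero is good.
\end{proposition}
\begin{proof}
Let $x$ be such a tuple. By appending points of $C$ with suitable signs we obtain a tuple $x'$ whose cycle is rationally equivalent to zero. By Lemmas \ref{lemconcat}, \ref{lemci} and \ref{lemgenerate} there is a good tuple with the same cycle as $x'$. Two signed tuples with the same cycle are obtained from each other by permutations and by inserting or removing pairs $(z,-z)$. Insertion preserves goodness by Lemma \ref{lemconcat}, and removal preserves it by Lemma \ref{lemcancel}. Hence $x'$ is good. By Lemma \ref{lemdelete}, so is $x$.
\end{proof}

We can now exchange a tuple for any other tuple of the same class.

\begin{proposition}\label{propexchange}
Let $B$ and $\beta$ be as in Definition \ref{defrelation}, let $b\in B(k)$ and let $e\in\Z$. Let $x$ and $x'$ be signed tuples of lengths $m$ and $m'$, both of class $\beta(b)$. If $(b,x)$ lies on a $\beta$-relation of dimension at least $m+e$, then $(b,x')$ lies on a $\beta$-relation of dimension at least $m'+e$.
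\end{proposition}
\begin{proof}
The tuple $(-x,x')$ is good by Proposition \ref{propgood}. By Lemma \ref{lemconcat} the point $(b,x,-x,x')$ lies on a $\beta$-relation of dimension at least $2m+m'+e$. Now apply Lemma \ref{lemcancel} $m$ times.
\end{proof}

The \emph{specialization} of a subvariety of $X^n$ is the special fiber of its closure in $\X^n$, taken after a finite extension of $R$ over whose fraction field the subvariety is defined.

\begin{theorem}\label{mainintext}
Assume $(\star)$ and let $\alpha\in A(X)$.
\begin{enumerate}
\item Let $x_1,\dots,x_m,y_1,\dots,y_n\in X_0(k)$ satisfy $\sum[x_i]=\sum[y_j]$ in $A(X_0)$. Then these points lift to points of $X$ which satisfy the same relation in $A(X)$.
\item The reduction maps $O_n(\alpha)\to O_n(\alpha_0)$ are surjective for all $n$ if and only if $\lambda(\alpha_0)=\lambda(\alpha)$.
\item If $\lambda(\alpha_0)=\lambda(\alpha)$, then every constant cycle subvariety of $X_0^n$ of class $\alpha_0$ is contained in the specialization of a constant cycle subvariety of $X^n$ of class $\alpha$.
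\end{enumerate}
\end{theorem}
\begin{proof}
(1) By Proposition \ref{propgood} the tuple $(x,-y)$ lies on a flat $0$-relation. It is therefore the reduction of a $\bar K$-point of this relation.

(2) Put $l=\lambda(\alpha)$. If $n:=\lambda(\alpha_0)<l$, then $O_n(\alpha)$ is empty and $O_n(\alpha_0)$ is not. Conversely, assume that $\lambda(\alpha_0)=l$. After a finite extension of $R$ we can represent $\alpha$ by $\beta=a_1+\dots+a_l$ with $a_j\in\X(R)$. The section $(a_1,\dots,a_l)$ of $\X^l$ is a $\beta$-relation of dimension $1=l+(1-l)$. Let $x\in O_n(\alpha_0)$. By Proposition \ref{propexchange} it lies on a $\beta$-relation $\Lambda\subset\X^n$ with
$$\dim\Lambda\geq n+1-l>n-\lambda(\alpha_0).$$
By Lemma \ref{lembound} the relation $\Lambda$ is not vertical. So $x$ is the reduction of a $\bar K$-point of $\Lambda$, and this point belongs to $O_n(\alpha)$.

(3) We keep the representative $\beta$. Let $V\subset X_0^n$ be a constant cycle subvariety of class $\alpha_0$, and let $k'$ be an algebraic closure of $k(V)$. There is a complete discrete valuation ring $R'$, faithfully flat over $R$, with residue field $k'$ (\cite[$0_{\mathrm{III}}$, 10.3.1]{EGA}). By Remark \ref{remlevel} we may apply (2) to $\X_{R'}$. The generic point of $V$, viewed as a $k'$-point, thus lifts to a point of class $\alpha$ with values in a finite extension $R''$ of $R'$. The closure of the image of $\Spec R''\to\X^n$ is a flat $\beta$-relation $\Lambda$ containing $V$. The irreducible components of $\Lambda_{\bar K}$ are constant cycle subvarieties of class $\alpha$. By flatness their specializations cover the special fiber of $\Lambda$, so one of them contains $V$.
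\end{proof}

\begin{remark}\label{remsupersingular}
The theorem fails without the assumption on the Picard number. Let $\X$ be the Fermat quartic over the Witt ring $W(\bar\F_p)$, with $p\equiv3\bmod 4$. Its special fiber is unirational (\cite{Sh74}), so the geometric generic point $x$ of the special fiber has class zero. Extend the base so that $x$ becomes rational. Every lift of $x$ maps to the generic point of $\X$, and therefore has non-zero class by Theorem \ref{facts}(3). Thus $O_1(\alpha)\to O_1(\alpha_0)$ is not surjective for $\alpha=0$.
\end{remark}

\section{Constant cycle curves}\label{seccurves}
Constant cycle curves are the one-dimensional constant cycle subvarieties of class zero. For this class the condition on the level always holds.

\begin{corollary}\label{corcurves}
Assume $(\star)$. An integral curve on $X_0$ is a constant cycle curve if and only if it is a component of the specialization of a constant cycle curve on $X$.
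\end{corollary}
\begin{proof}
The components of the specialization of a constant cycle curve are constant cycle curves by Lemma \ref{lemspec}. Conversely, by Theorem \ref{mainintext}(3) a constant cycle curve on $X_0$ is contained in the specialization of a constant cycle subvariety $D\subset X$ of class zero. Clearly $D$ is not a point, and $D\neq X$ by Theorem \ref{facts}(3).
\end{proof}

The statement extends to an arbitrary base.

\begin{corollary}\label{corbase}
Let $\Y\to T$ be a smooth projective family of K3 surfaces over an integral noetherian scheme with generic point $\eta$. Let $Y$ be a geometric fiber over a point $t\neq\eta$, of Picard number less than $22$, and let $Z\subset Y$ be a constant cycle curve. Then there is an integral curve $D\subset\Y_\eta$, whose geometric components are constant cycle curves, such that the closure of $D$ in $\Y$ contains the image of $Z$.
\end{corollary}
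\begin{proof}
Choose a morphism $\Spec R\to T$ with image $\{\eta,t\}$, where $R$ is a complete discrete valuation ring whose residue field is an algebraically closed extension of the ground field of $Y$. Corollary \ref{corcurves} gives a constant cycle curve on $\Y_{\bar K}$ whose specialization contains the base change of $Z$. Let $\xi\in\Y_\eta$ be the image of its generic point. Then $\xi$ has class zero, so by Theorem \ref{facts}(3) it is not the generic point of $\Y_\eta$. It is not a closed point either, since closed points have finite preimage in $\Y_{\bar K}$. We take for $D$ the closure of $\xi$ in $\Y_\eta$.
\end{proof}

This applies to a locally complete family of polarized K3 surfaces through a given complex projective K3 surface. So all constant cycle curves on special surfaces come from the generic one. This includes the fixed curves of non-symplectic automorphisms of finite order (see \cite{Hu14}), even when neither the automorphism nor the class of the curve deforms.

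\begin{corollary}
Assume $(\star)$ and that $X_0$ is a Kummer surface over $\bar\F_p$ with $p>2$. Then every integral curve on $X_0$ is a component of the specialization of a constant cycle curve on $X$.
\end{corollary}
\begin{proof}
Huybrechts proves in \cite{Hu14} that every curve on a Kummer surface over $\bar\F_p$ is a constant cycle curve. Now apply Corollary \ref{corcurves}.
\end{proof}

The surface $X$ need not be a Kummer surface here. Our argument gives no control over the other components of the specialization. In view of \cite{CGL22} we ask the following.

\begin{quest}
In Corollary \ref{corcurves}, can the curve on $X$ be chosen such that all other components of its specialization are rational?
\end{quest}

\section{A lifting theorem for vector bundles}\label{secbundles}
In this section we apply Proposition \ref{propexchange} to a base $B$ which parametrizes vector bundles. We represent second Chern classes by degeneracy loci. The following lemma is the dimension count used by Voisin in \cite{Vo15} to bound the level of $c_2$.

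\begin{lemma}\label{lemdegeneracy}
Let $E$ be a simple vector bundle of rank $r\geq2$ on a K3 surface $Y$ over an algebraically closed field. Assume that $H^1(E)=H^2(E)=0$ and that $H^0(E)\to E/\mathfrak m_y^2E$ is surjective for all closed points $y\in Y$. Put $N=\deg c_2(E)$ and $2n=\dim\Ext^1(E,E)$.
\begin{enumerate}
\item The Grassmannian of subspaces $W\subset H^0(E)$ of dimension $r-1$ has dimension $N-n$.
\item For general $W$ the degeneracy scheme $Z$ of $W\otimes\O_Y\to E$ is finite and reduced.
\item If $Z$ is finite, then its class is $c_2(E)$, and $Z$ and $\det E$ determine the pair $(E,W)$ up to isomorphism.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Put $h=h^0(E)$. Riemann--Roch gives $h=2r+c_1^2/2-N$ and $n=c_1^2/2-r(h-r)+1$. Hence $N-n=(r-1)(h-r+1)$.

(2) Fix $y\in Y$. Among the first order jets at $y$ of maps $\O_Y^{r-1}\to E$, those of corank at least two form a subset of codimension at least $6$. Those of corank one which are not transverse to the degeneracy stratum form a subset of codimension $3$. Since $\dim Y=2$ and global sections generate the jets, a general map avoids both subsets at all points.

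(3) The first statement is a special case of \cite[14.4]{Fu98}. Put $M=\det E$. There is an exact sequence
$$0\to W\otimes\O_Y\to E\to I_Z\otimes M\to0.$$
By Serre duality its extension class is identified with the connecting map in
$$\Hom\big(H^1(I_Z\otimes M),W\otimes H^2(\O_Y)\big).$$
This map is an isomorphism because $H^1(E)=H^2(E)=0$. So the sequence is the universal extension of $I_Z\otimes M$ by a trivial bundle.
\end{proof}

\begin{theorem}\label{bundlesintext}
Assume $(\star)$. Let $E_0$ be a simple vector bundle on $X_0$ whose determinant lifts to $\X$. Let $\alpha\in A(X)$ satisfy $\alpha_0=c_2(E_0)$ and $\lambda(\alpha)=\lambda(\alpha_0)$. Then, after a finite extension of $R$, the bundle $E_0$ lifts to a vector bundle $E$ on $\X$ with $c_2(E|_X)=\alpha$ in $A(X)$.
\end{theorem}
\begin{proof}
If $E_0$ has rank one, then $\alpha_0=0$, hence $\alpha=0$, and there is nothing to prove. Let the rank be $r\geq2$. Put $l=\lambda(\alpha)$ and $2n=\dim\Ext^1(E_0,E_0)$. After a finite extension of $R$ we represent $\alpha$ by $a_1+\dots+a_l$ with $a_j\in\X(R)$.

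Simple sheaves on the fibers of $\X$ are parametrized by an algebraic space over $R$ (\cite{AK80}). It is smooth over $R$ of relative dimension $2n$ at $E_0$, by the argument of \cite{Muk84}. Indeed, the trace $\Ext^2(E_0,E_0)\to H^2(\O_{X_0})$ is an isomorphism since $E_0$ is simple, and it sends the obstruction to lifting a bundle to the obstruction to lifting its determinant. We therefore find a smooth integral affine $R$-scheme $U$ of relative dimension $2n$, \'etale over this space, a point $b_0\in U(k)$, and a family $\E$ of simple vector bundles over $U$ with $\E_{b_0}\cong E_0$.

By Theorem \ref{facts}(2), twisting by $L$ does not change $c_2$ in the groups $A$. So we may assume that all bundles $\E_b$ satisfy the assumptions of Lemma \ref{lemdegeneracy}. Let $N=\deg c_2(E_0)$. Let $G$ be the scheme of triples consisting of a point $b$ of $U$, a subspace $W\subset H^0(\E_b)$ of dimension $r-1$ with finite reduced degeneracy scheme, and an ordering of the $N$ points of this scheme. Then $G$ is finite \'etale over an open subset of a Grassmann bundle over $U$. By Lemma \ref{lemdegeneracy} the morphisms
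$$U\xleftarrow{\ \pi\ }G\xrightarrow{\ \varphi\ }\X^N$$
have the following properties. The map $\pi$ is smooth and surjective of relative dimension $N-n$. For every geometric point $g$ of $G$, the tuple $\varphi(g)$ has class $c_2(\E_{\pi(g)})$. Finally, $\varphi$ is quasi-finite. For the last property we use that $\det\E_b$ is locally constant on the geometric fibers of $U$ over $R$, that each isomorphism class of bundles occurs only finitely often, and that the automorphisms of $\E_b$ are scalars.

After replacing $U$ by an \'etale neighborhood of $b_0$, the map $\pi$ has a section $\sigma$. Choose an integral projective $R$-scheme $B$, containing $U$ as an open subscheme, to which $\varphi\circ\sigma$ extends. Denote the extension by $(z_1,\dots,z_N):B\to\X^N$ and put
$$\beta=z_1+\dots+z_N-a_1-\dots-a_l.$$
For a geometric point $b$ of $U$ we have $\beta(b)=c_2(\E_b)-\sum[a_j]$. In particular $\beta(b_0)=0$.

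Let $G'$ be the connected component of $G$ containing $\sigma(U)$. Let $\Lambda$ be the closure of the image of
$$(\pi,\varphi,a_1,\dots,a_l):G'\to B\times_R\X^{N+l}.$$
It is a $\beta$-relation with $N$ positive and $l$ negative signs, and it contains a closed point over $b_0$. Its dimension is
$$2n+(N-n)+1=(N+l)+(n+1-l).$$
Since $\beta(b_0)=0$, we can apply Proposition \ref{propexchange} with $x'$ the empty tuple. We obtain an integral closed subscheme $\Gamma\subset B$ through $b_0$ on which $\beta$ vanishes, with $\dim\Gamma\geq n+1-l$.

Suppose that $\Gamma$ is vertical. Take an irreducible component of $\pi^{-1}(\Gamma\cap U)$ and the closure of its image under $\varphi$. This is a constant cycle subvariety of $X_0^N$ of class $\alpha_0$ and of dimension
$$\dim\Gamma+N-n\geq N+1-l>N-\lambda(\alpha_0),$$
which contradicts Lemma \ref{lembound}. So $\Gamma$ is flat over $R$. After a finite extension of $R$ there is a morphism $\Spec R\to\Gamma$ through $b_0$. It factors through the open subscheme $\Gamma\cap U$, and the pullback of $\E$ is the required bundle.
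\end{proof}

\end{document}
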